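# Bulk Universality of Deterministic Quantum Graphs of Bounded Degree

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the Laplacian with Kirchhoff vertex conditions on metric graphs whose edge lengths are bounded and rationally independent. The underlying graphs may be any sequence of expanders with degrees between $3$ and $d$ and logarithmic girth. Nothing in the model is random. We prove two results in the limit of large graphs. (i) The local eigenvalue statistics, averaged along the spectrum of a single graph, converge to those of the Gaussian Orthogonal Ensemble. (ii) All but a polynomially small proportion of the eigenfunctions are completely delocalized and equidistributed. This proves the Bohigas–Giannoni–Schmit conjecture for these quantum graphs, which include the Lubotzky–Phillips–Sarnak graphs with explicit edge lengths.

## 1. Introduction

Bohigas, Giannoni and Schmit [BGS] conjectured that the spectrum of an individual quantum system with chaotic classical dynamics has the local statistics of a random matrix. For systems with time-reversal symmetry the relevant ensemble is the Gaussian Orthogonal Ensemble (GOE).

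Kottos and Smilansky [KS] proposed metric graphs as a test of this conjecture. They found numerically that graphs with rationally independent edge lengths have statistics close to the GOE. The conjecture in this setting is that the agreement becomes exact for large, well-connected graphs. Some hypothesis is needed, since star graphs are an exception [BK], and Tanner [T] proposed a condition on the spectral gap. There are physical derivations by supersymmetry [GA, PW], but the mathematical problem for deterministic graphs is recorded as open in [MO].

Much more is known when the graph is random. Huang, McKenzie and Yau [HMY] proved edge universality for random regular graphs of fixed degree by deriving microscopic loop equations. Bulk universality for that model followed in [O, HHW]. These works use the freedom to resample the graph.

In this paper we prove GOE statistics for individual graphs of bounded degree, with the standard Laplacian, under hypotheses that can be checked on explicit examples.

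### 1.1. Main Results

Let $\Gamma$ be a connected graph with $N/2$ edges. Each edge $e$ is an interval of length $|e|$, and $|\Gamma|=\sum_e|e|$. The Laplacian acts as $-f''$ on each edge. At a vertex, $f$ is continuous and its outgoing derivatives sum to zero. We write the positive eigenvalues as $k_1^2\le k_2^2\le\cdots$, with orthonormal eigenfunctions $f_n$. By Weyl's law, the numbers $|\Gamma|k_n$ have mean spacing $\pi$.

**Assumption 1.1.** We consider a sequence of metric graphs with $N\to\infty$ such that, for constants $d,\mathfrak g,\mathfrak l>0$:

1. all degrees lie in $[3,d]$, and the girth is at least $\mathfrak g\log N$;
2. the first nonzero eigenvalue of the combinatorial Laplacian is at least $N^{-o(1)}$;
3. the edge lengths lie in $[1,\mathfrak l]$ and are linearly independent over $\mathbb Q$.

Let $\mathrm{Sine}_1$ be the bulk point process of the GOE, normalized to have intensity $1/\pi$.

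**Theorem 1.2.** *Adopt Assumption 1.1, and let $k$ be uniform in $[0,T]$. As $T\to\infty$, the point process $\sum_n\delta_{|\Gamma|(k_n-k)}$ has a limit in law $\Xi_\Gamma$. As $N\to\infty$, $\Xi_\Gamma$ converges in law to $\mathrm{Sine}_1$, and all its correlation measures converge vaguely to those of $\mathrm{Sine}_1$. Moreover, for $m\ge1$ and $F\in C_c([0,\infty)^m)$,*
$$\lim_{N\to\infty}\lim_{n\to\infty}\frac1n\sum_{i\le n}F\big(|\Gamma|(k_{i+1}-k_i),\dots,|\Gamma|(k_{i+m}-k_{i+m-1})\big)$$
*exists and equals the mean of $F$ over $m$ consecutive gaps of $\mathrm{Sine}_1$.*

Our second result concerns eigenfunctions.

**Theorem 1.3.** *Adopt Assumption 1.1. For every $D>0$ there is $c>0$ such that the following holds for every $\mathfrak a>0$ and all large $N$. Given numbers $b_e\in[-1,1]$, all indices $n$ outside a set of upper density $N^{-D}$ satisfy*
$$\|f_n\|_\infty\le N^{-1/2+\mathfrak a},\qquad \Big|\sum_eb_e\int_e|f_n|^2-\sum_eb_e\frac{|e|}{|\Gamma|}\Big|\le N^{-c}.$$

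The Ramanujan graphs of [LPS] have logarithmic girth, and the square roots of the primes are rationally independent. This gives explicit examples.

**Corollary 1.4.** *Take the Lubotzky–Phillips–Sarnak graphs of a fixed degree. Give the $i$-th edge the length $\sqrt{p_i}/\lfloor\sqrt{p_i}\rfloor$, where $p_i$ is the $i$-th prime. The level spacing distributions of these metric graphs converge to the Gaudin–Mehta distribution of the GOE.*

We obtain no rate of convergence in Theorem 1.2, and we do not treat graphs with short cycles.

### 1.2. Proof ideas

**Loop equations.** Averaging over $k$ makes the phases $e^{ik|e|}$ independent and uniform [BG]. Integration by parts in these phases gives the loop equations of the GOE, provided that individual eigenvectors have Gaussian fourth moments with a polynomially small error. Bourgade and Huang [BH] proved that these equations characterize $\mathrm{Sine}_1$. Their theorem is the only universality result that we use.

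**Local resampling on a fixed graph.** As in [BHY, HY, HMY], we compare the Green's function with that of a tree and resample the boundary of a neighborhood. A switching joins that boundary to uniformly chosen vertices, so one step reaches the whole graph. Resampling phases has only a local effect. We show instead that it makes the local intensity of a wave almost harmonic for a Markov chain, which describes how flux divides at the vertices. This chain has an explicit stationary measure, and expansion makes it mix. The cancellations come mostly from the signs of the phases, on which the chain does not depend.

**From a spectral window to one eigenvector.** A local law sees windows that contain $N^{\mathfrak w}$ eigenvalues. To reach a single eigenvector, we regard a moment as a multilinear form on the window and remove all its traces. The traceless part, evaluated on columns of the Green's function, obeys the same resampling estimates as the Green's function. All errors are then proportional to the traceless part itself. The resulting inequality shows that it is small even when summed over the window.

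### 1.3. Related Work

The closest work is that of He, Huang and Wang [HHW] on random regular graphs. They also pass from polynomial fourth-moment estimates for eigenvectors to the criterion of [BH]. Their moment estimates refine the entropy argument of Backhausz and Szegedy [BS], which uses the randomness of the graph. Maltsev and Osman [MO] computed mesoscopic variances for two ensembles of random quantum graphs. The relation between the spectrum of a quantum graph and the eigenphases of its scattering matrix was studied in [BG, BW].

Quantum ergodicity on deterministic expanders was proved in [AL, AS]. Non-backtracking coordinates, and a Markov operator built from tree Green's functions, appear in [AS]. Delocalization on trees with weak disorder is proved in [ASW, FHS, AISW]. Our phases are uniformly distributed, so the disorder is not weak. As in [FHS], we control the tree recursion through a hyperbolic distance.

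### 1.4. Outline of the Paper

Section 2 introduces the scattering matrix and the tree approximation. Section 3 states the local law and the Gaussian moment theorem, and deduces Theorems 1.2 and 1.3 from them. Section 4 develops the resampling estimates. They are used to prove the local law in Section 5 and the moment theorem in Section 6. Appendix A contains the proofs of the results in Section 2.

### 1.5. Notation

We write $X\prec Y$ if $\mathbb P(|X|>N^\varepsilon Y)\le N^{-D}$ for all $\varepsilon,D>0$ and large $N$. In Sections 2.3, 4, 5, 6, A.2 and A.3 a small $\varepsilon>0$ is fixed, and $\lesssim$ and $O(\cdot)$ hide a factor $CN^{C\varepsilon}$. The constants $C$ in exponents depend only on $d$ and on the orders of the tensors involved. Error bounds for matrices are entrywise. The vectors $\delta_x$ are the coordinate vectors.

## 2. Preliminaries

### 2.1. The scattering matrix

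Let $\mathsf H$ be the set of the $N$ half-edges. A half-edge $h$ has a vertex $v(h)$ and belongs to the edge $\{h,\bar h\}$. Given phases $\omega_e=e^{i\theta_e}$, write $\omega_h=\omega_e$ for $h\in e$.

On $\mathbb C^{\mathsf H}$, let $S$ be block diagonal, with block $\frac2{\deg v}\mathbf 1\mathbf 1^\top-I$ at the vertex $v$. Let $(J\psi)(h)=\omega_h\psi(\bar h)$. Then $S$ is a real symmetric involution and $J$ is symmetric and unitary. For $|z|<1$, set
$$U=SJ,\qquad G=(1-zU)^{-1},\qquad K=GS=(S-zJ)^{-1}=K^\top.\tag{2.1}$$
We write $\Pi_e$ for the projection onto $\mathbb C^e$, and $J_e$, $G|_e$ for the $2\times2$ blocks at $e$.

Let $k>0$. Consider the function equal to $\psi(h)e^{ikx}+\psi(\bar h)e^{ik(|e|-x)}$ on each edge $e=\{h,\bar h\}$, where $x$ is the distance from $v(h)$. It satisfies the vertex conditions exactly when $U\psi=\psi$ with $\omega_e=e^{ik|e|}$ [KS].

From now on the $\omega_e$ are independent and uniform on the circle. Write $\omega_e=\chi_e\sqrt{\omega_e^2}$ with a fixed branch of the root. The *signs* $\chi_e$ are independent, uniform, and independent of $\omega^2=(\omega_e^2)_e$.

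The conjugation $\mathcal C\psi=S\bar\psi$ does not depend on $\omega$, and $\mathcal CU\mathcal C=U^{-1}$. Hence there is an orthonormal basis with
$$U\psi_k=e^{i\lambda_k}\psi_k,\qquad \mathcal C\psi_k=\psi_k,\qquad\lambda_k\in(-\pi,\pi].$$

### 2.2. Reflection coefficients of trees

Put $L=\lfloor\frac1{100}\min(\mathfrak g,1/\log d)\log N\rfloor$. The girth is at least $100L$, and $d^L\le N^{1/100}$.

Write $h\to f$ if $\bar f$ is a half-edge at $v(h)$ other than $h$, and call $f$ a child of $h$. Let $\mathcal S_k(h)$ be the $k$-th generation of descendants of $h$, with $\mathcal S_0(h)=\{h\}$. Let $\mathcal B_k(h)$ be the set of edges in generations $1,\dots,k$.

Let $\mathcal T$ be a deterministic set of edges in a ball of radius $20L$. Set $\omega^{\mathcal T}_e=\omega_e\mathbf 1_{e\in\mathcal T}$, so that the other edges absorb. With $y(q)=(1-q)/(1+q)$, define for $h$ in the ball
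$$y(r^{\mathcal T}_h)=\sum_{h\to f}y(q^{\mathcal T}_f),\qquad q^{\mathcal T}_f=(z\omega_f^{\mathcal T})^2r^{\mathcal T}_f,\qquad \tau^{\mathcal T}(h,f)=z\omega^{\mathcal T}_f\frac{1+r_h^{\mathcal T}}{1+q_f^{\mathcal T}}.\tag{2.2}$$
The recursion terminates, and $|r_h^{\mathcal T}|<1$ for $|z|\le1$. Put $\gamma^{\mathcal T}_h=(1-|r^{\mathcal T}_h|^2)^{-1}$. For $f\in\mathcal S_k(h)$, let $\tau^{\mathcal T}(h,f)$ be the product of the one-step amplitudes along the path from $h$ to $f$.

**Proposition 2.1.** *The following hold uniformly in $\mathcal T$, $h$ and $|z|\le1$.*

*(a) $\mathbb E(\gamma_h^{\mathcal T})^p\le C_p$ for every $p$.*

*(b) For $m,D>0$ there is $c>0$ such that, if $m\log N\le k\le40L$, then with probability at least $1-N^{-D}$,*
$$\max_{f\in\mathcal S_k(h)}|\tau^{\mathcal T}(h,f)|\le N^{-c},\quad \big|r_h^{\mathcal T}-r_h^{\mathcal T\cap\mathcal B_{k-1}(h)}\big|\le N^{-c},\quad\Big|\sum_{f\in\mathcal S_k(h)}\tau^{\mathcal T}(h,f)^2a_f\Big|\le N^{-c}\max_f|a_f|.\tag{2.3}$$
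*Here the $a_f$ are any functions of the phases outside generation $k$.*

*(c) $r_h^{\mathcal T}(z)-r_h^{\mathcal T}(1)\prec N^{1/4}|1-z|$ when $|1-z|\le1/2$.*

### 2.3. Parameters and the local Green's function

Fix $D$ and a bound $n_0$ on the orders of tensors. *With high probability* means outside an event of probability $N^{-D+C}$. Since $D$ is arbitrary, the loss $C$ is harmless.

Let $\xi_*=N^{-c_*}$, with $c_*\le1/100$, be a bound that is valid in (2.3) for $k\ge L/2$. Each application will specify a power $\xi_0$ of $N$ with $\xi_*^{1/4}\le\xi_0<1$. For $1\le j\le j_*=12+4n_0^2$, choose successively integers $\ell_j\asymp\log N$ and negative powers $\xi_j$ of $N$ such that, with $M_j=d^{\ell_j}$,
$$\ell_1\le L/100,\qquad M_j^{\mathfrak C}\le\xi_{j-1}^{-1},\qquad \xi_j^{-\mathfrak C}\le M_j,\tag{2.4}$$
and such that $\xi_j^2$ is a valid bound in (2.3) for $k\ge\ell_j$. Here $\mathfrak C=\mathfrak C(d,n_0)$ is large. Thus $\xi_0\ll\xi_1\ll\cdots\ll\xi_{j_*}\ll1$. The number $\varepsilon$ is chosen last, so small that $N^{\mathfrak C\varepsilon}\le\xi_{j_*}^{-1}$.

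Fix $1/6\le|z|<1$. Let $\overline\Omega=\overline\Omega(z)$ be the event that $\gamma^{\mathcal T}_h\le N^\varepsilon$ and that the first two estimates in (2.3) hold with the bounds just specified. We require this for all $h$ and $k$, and for every $\mathcal T$ that is a ball of radius $10L$ or a set $\mathcal B_L(h')$. This event depends only on $\omega^2$ and holds with high probability.

Put $r_h=r_h^{\mathcal B_L(h)}$, $q_h=z^2\omega_h^2r_h$ and $\gamma_h=(1-|r_h|^2)^{-1}$. On $\overline\Omega$, for the sets $\mathcal T$ above,
$$r_h^{\mathcal T}=r_h+O(\xi_*)\qquad\text{whenever }\mathcal B_{\lceil L/2\rceil}(h)\subset\mathcal T.\tag{2.5}$$
Define
$$\begin{gathered}\alpha_h=\sqrt{\gamma_h}\,(\delta_h-z\omega_hr_h\delta_{\bar h}),\qquad\beta_h=\sqrt{\gamma_h}\Big(r_h\delta_h+\sum_{h\to f}\frac{1+r_h}{1+q_f}\delta_{\bar f}\Big),\\ t(h,f)=z\omega_f\sqrt{\frac{\gamma_h}{\gamma_f}}\,\frac{1+r_h}{1+q_f}\qquad(h\to f),\end{gathered}\tag{2.6}$$
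and extend $t$ multiplicatively to descendants. Note that $t(h,f)$ is a function of $\omega^2$ times the product of the signs along the path. The *local Green's function* $\mathcal K$ is the matrix defined by
$$\mathcal K\alpha_h=u_h:=\sum_{0\le k<L}\ \sum_{f\in\mathcal S_k(h)}t(h,f)\beta_f.\tag{2.7}$$
For $e=\{h,\bar h\}$ let $R_e=\operatorname{diag}(r_h,r_{\bar h})$.

**Lemma 2.2.** *The following hold on $\overline\Omega$.*

*(a) Each $\delta_h$ is a combination of $\alpha_h,\alpha_{\bar h}$ with coefficients $O(1)$. With an error supported on boundedly many half-edges,*
$$\alpha_h-\sum_{h\to f}t(h,f)\alpha_f=(S-zJ)\beta_h+O(\xi_*).\tag{2.8}$$
*For $k\le L$ we have $\sum_{f\in\mathcal S_k(h)}|t(h,f)|^2\lesssim1$, and each $|t(h,f)|$ is $O(\xi_j^2)$ if $k\ge\ell_j$. For $k\le L/3$,*
$$t(h,f)=\sqrt{\gamma_h/\gamma_f}\;\tau^{\mathcal B_L(h)}(h,f)\,(1+O(\xi_*)).\tag{2.9}$$

*(b) The columns of $\mathcal K$ have $\ell^2$ norm $O(1)$, and*
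$$(S-zJ)\mathcal K=1+O(\xi_*),\qquad\mathcal K^\top=\mathcal K+O(\xi_*),\qquad\mathcal K|_e=R_e(1-zJ_eR_e)^{-1}.\tag{2.10}$$

*(c) Let $\omega,\omega'\in\overline\Omega$ agree outside a set $F$ of edges, and put $\Delta=z(J'-J)$. Then*
$$\mathcal K'-\mathcal K=\mathcal K'\Delta\mathcal K+O(|F|\xi_*).\tag{2.11}$$
*If $\mathcal B_{\ell_j}(h)\cap F=\emptyset$, then*
$$\|\alpha_h'-\alpha_h+\Delta u_h\|_1\lesssim|F|\xi_j^2.\tag{2.12}$$

The division of flux is described by the matrix $\pi(h,f)=|t(h,f)|^2\mathbf 1_{h\to f}$. Let $\mu$ be the probability measure on $\mathsf H$ proportional to
$$\frac{(1-|r_h|^2)(1-|q_{\bar h}|^2)}{|1-r_hq_{\bar h}|^2}.$$

**Lemma 2.3.** *On $\overline\Omega$, the row sums of $\pi$ are at most $1+O(\xi_*)$. There is an integer $T\lesssim1$ such that, for $k\le L$, all entries of $(\frac{1+\pi}2)^T\pi^k$ are $O(1/N)$. If $1-|z|\le\xi_*$, each row of this matrix is within $O(\xi_*)$ of $\mu$ in $\ell^1$.*

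## 3. Main Estimates and Proofs of the Main Results

### 3.1. Main Theorems

Our first estimate is a local law down to the optimal scale.

**Theorem 3.1.** *For every $D$ there is $c>0$ such that, for every $\mathfrak a>0$ and large $N$, the following holds with probability at least $1-N^{-D}$. For all $z$ with $N^{-1+\mathfrak a}\le\eta:=1-|z|\le5/6$,*
$$\max_{x,y}|(K-\mathcal K)_{xy}|\le N^{\mathfrak a/4}(N\eta)^{-1/2}+N^{-c},\qquad\max_{x,y}|K_{xy}|\le N^{\mathfrak a}.\tag{3.1}$$

We have
$$2\operatorname{Re}G_{xx}-1=\sum_k|\psi_k(x)|^2\frac{1-|z|^2}{|1-ze^{i\lambda_k}|^2}.$$
So (3.1) implies
$$\max_k\|\psi_k\|_\infty^2\prec N^{-1},\qquad\max_{\text{arcs }I,\ |I|=1/N}\#\{k:\lambda_k\in I\}\prec1.\tag{3.2}$$

With $R_e$ evaluated at $z=1$, define
$$\mathcal G_e=(1-R_eJ_e)^{-1},\quad\rho_e=\mathcal G_e+\mathcal G_e^*-1,\quad B_e=i(\mathcal G_e^*-\mathcal G_e),\quad\Theta_e=\rho_e\bar J_e.\tag{3.3}$$
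The matrix $\Theta_e=(J_e-J_eR_eJ_e)^{-1}+(J_e-\bar R_e)^{-1}-\bar J_e$ is symmetric. Combine $G=1+zKJ$ with (2.10), (3.1) and Proposition 2.1(c), the last on a fine net. With probability at least $1-N^{-D}$, for $z$ as in Theorem 3.1 with $|1-z|\le N^{-3/4}$,
$$G|_e=\mathcal G_e+O\big(N^{\mathfrak a/4}(N\eta)^{-1/2}+N^{-c}\big).\tag{3.4}$$

We call $(b_e)$ a family of *local weights* if $\max_e|b_e|\prec1$ and each $b_e$ is a function of $\omega_e$ and of the $\omega_{e'}^2$ within distance $L+1$ of $e$. Write $\langle b\rangle=N^{-1}\sum_eb_e$.

If local weights have bounded moments, then $\langle b\rangle-\mathbb E\langle b\rangle\prec N^{-1/4}$. Indeed, the edges split into at most $N^{1/10}$ classes on each of which the weights are independent. By Proposition 2.1(a), this applies to polynomials in the entries of (3.3).

The matrix $B_e+i\rho_e=i(2\mathcal G_e^*-1)$ is antiholomorphic in $\omega_e$ and equals $iI$ at $\omega_e=0$. Averaging it and its square over $\omega_e$ gives
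$$\mathbb E\operatorname{tr}\rho_e=2,\qquad\mathbb E\operatorname{tr}B_e=\mathbb E\operatorname{tr}\rho_eB_e=0,\qquad\mathbb E\operatorname{tr}B_e^2=\mathbb E\operatorname{tr}\rho_e^2-2.\tag{3.5}$$

Our second estimate says that the vectors $\sqrt N\,\Pi_e\psi_k$ have the even moments of independent Gaussian vectors with covariance $\Theta_e$.

**Theorem 3.2.** *For every even $p$ and every $D$ there are $\mathfrak w,c>0$ with the following property. Let $b_e$ be local weights, and let $x_{e,1},\dots,x_{e,p}\in e$ be deterministic. With probability at least $1-N^{-D}$, whenever $|\lambda_{k_i}|\le N^{-1+\mathfrak w}$ for all $i$,*
$$N^{p/2-1}\sum_eb_e\prod_{i=1}^p\psi_{k_i}(x_{e,i})=\sum_{\mathfrak m}\Big\langle b_e\prod_{\{i,j\}\in\mathfrak m}\mathbf 1_{k_i=k_j}\Theta_e(x_{e,i},x_{e,j})\Big\rangle+O(N^{-c}).\tag{3.6}$$
*The sum is over the pairings $\mathfrak m$ of $\{1,\dots,p\}$.*

### 3.2. Loop equations

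Put $x_k=N\lambda_k/2$. For $w\in\mathbb C\setminus\mathbb R$, define
$$C_w=\sum_k\cot\Big(\frac{x_k-w}N\Big)\psi_k\psi_k^*,\qquad s(w)=\frac1N\operatorname{tr}C_w,\qquad s[w,w']=\frac{s(w)-s(w')}{w-w'}.$$
The function $s$ is a Nevanlinna function. Its representing measure is the counting measure of the points $x_k+\pi N\mathbb Z$.

We use the following case of the criterion of Bourgade and Huang.

**Theorem 3.3** ([BH, Theorem 1.9], with $\beta=1$). *Let $s=s_N$ be random Nevanlinna functions whose representing measures are locally finite counting measures, extended by $s(\bar w)=\overline{s(w)}$. Suppose that each $s(w)$ has finite moments of all orders. Suppose that for every $p\ge1$, uniformly for $w_1,\dots,w_p$ in compact subsets of $\mathbb C\setminus\mathbb R$,*
$$\mathbb E\Big[\big(s'(w_1)+s(w_1)^2+1\big)\prod_{j=2}^ps(w_j)+2\sum_{j=2}^p\partial_{w_j}s[w_1,w_j]\prod_{i\ne1,j}s(w_i)\Big]\longrightarrow0.\tag{3.7}$$
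*Then the representing measures converge in law to $\mathrm{Sine}_1$ in the vague topology.*

**Proposition 3.4.** *The function $s$ defined above satisfies (3.7). All moments of $s(i)$ are bounded uniformly in $N$.*

*Proof.* We have $C_w=i(U+\zeta)(U-\zeta)^{-1}$ with $\zeta=e^{2iw/N}$, and $\partial_{\theta_e}U=iU\Pi_e$. Therefore
$$\partial_{\theta_e}C_w=-\tfrac12(C_w+i)\Pi_e(C_w-i),\qquad\partial_wC_w=(1+C_w^2)/N.$$
For $a_e(w)=\operatorname{tr}\Pi_eC_w$, this gives
$$\partial_{\theta_e}a_e=-\tfrac12\operatorname{tr}(\Pi_eC_w)^2-1,\qquad\partial_{\theta_e}s=-\tfrac12\partial_wa_e.$$
Set $I(w,w')=\langle a_e(w)a_e(w')\rangle$ and $H(w)=1+\langle\operatorname{tr}(\Pi_eC_w)^2\rangle$. The $\theta_e$-derivative of $a_e(w_1)\prod_{j\ge2}s(w_j)$ has mean zero. Summing over $e$, we obtain
$$\mathbb E\Big[H(w_1)\prod_{j\ge2}s(w_j)+\sum_{j\ge2}\partial_{w_j}I(w_1,w_j)\prod_{i\ne1,j}s(w_i)\Big]=0.\tag{3.8}$$
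The integrand is bounded by $N^{Cp}$. We may thus work on an event of probability $1-N^{-D}$, with $D$ large.

Define the deterministic numbers
$$\kappa_1=\mathbb E\langle(\operatorname{tr}\rho_e)^2\rangle,\quad\kappa_2=\mathbb E\langle\operatorname{tr}\rho_e^2\rangle,\quad\kappa_3=\mathbb E\langle\operatorname{tr}\rho_e\operatorname{tr}B_e\rangle,\quad\kappa_4=\mathbb E\langle(\operatorname{tr}B_e)^2\rangle.$$
They are bounded, and $\kappa_2\ge1$ by (3.5).

Let $W=N^{\mathfrak w}$, with $\mathfrak w\le1/4$ small enough for Theorem 3.2 with orders $2$ and $4$. Since $\bar\psi_k=S\psi_k=e^{-i\lambda_k}J\psi_k$, we have
$$\Pi_e^{kl}:=\psi_k^*\Pi_e\psi_l=e^{-i\lambda_k}\psi_k^\top J_e\psi_l.$$
Hence (3.6) gives, for $|x_k|,|x_l|\le W/2$ and up to errors $O(N^{-c})$,
$$\begin{aligned}N\sum_e\Pi_e^{kk}\Pi_e^{ll}&=\kappa_1+2\kappa_2\mathbf 1_{k=l},&\sum_e\Pi_e^{kk}\operatorname{tr}B_e&=\kappa_3,\\N\sum_e\Pi_e^{kl}\Pi_e^{lk}&=\kappa_2+(\kappa_1+\kappa_2)\mathbf 1_{k=l},\qquad&\sum_e\psi_k^*B_e\psi_k&=0.\end{aligned}\tag{3.9}$$

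Next we separate the distant eigenvalues. Write
$$C_w=N\sum_k\varphi_w(x_k)\psi_k\psi_k^*+\tfrac12\big(C_{i\sqrt W}+C_{i\sqrt W}^*\big),$$
where
$$\varphi_w(x)=\frac1{x-w}-\frac x{x^2+W}+O\big(\sqrt W/N^2\big).$$
The last matrix equals $i(G^*-G)$ at $z=e^{-2\sqrt W/N}$. By (3.4), its block at $e$ is $B_e+O(N^{-c})$. By (3.2),
$$\sum_k|\varphi_w(x_k)|\prec1,\qquad\sum_{|x_k|>W/2}|\varphi_w(x_k)|\prec W^{-1}.$$
By (3.2) and (3.5),
$$\sum_k\varphi_w(x_k)=s(w)+O(N^{-c}),\qquad\sum_k\varphi_w(x_k)\varphi_{w'}(x_k)=s[w,w']+O(N^{-c}).$$
The left sides of (3.9) are $\prec1$ for all $k,l$, again by (3.2). Inserting the decomposition of $C_w$, we conclude that
$$\begin{aligned}I(w,w')&=\kappa_1s(w)s(w')+2\kappa_2s[w,w']+\kappa_3(s(w)+s(w'))+\kappa_4+O(N^{-c}),\\H(w)&=\kappa_2\big(s'(w)+s(w)^2+1\big)+\kappa_1s'(w)+O(N^{-c}).\end{aligned}\tag{3.10}$$
The constant term of $H$ comes from the last identity in (3.5). The errors are uniform on compact sets, so Cauchy's formula allows us to differentiate them.

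Substitute (3.10) into (3.8) and use $s\prec1$. The coefficient of $\kappa_2$ is the expression in (3.7). The coefficients of $\kappa_1$ and $\kappa_3$ are the derivatives at $u=0$ of $\mathbb E\prod_{j\ge1}s(w_j+u)$ and $\mathbb E\prod_{j\ge2}s(w_j+u)$. Both vanish, because a common rotation of all phases preserves their law and translates $s$. This proves (3.7).

Finally, apply (3.7) with $w_1=i$, with $n-2$ further copies of $i$, and with $n$ copies of $-i$. The derivatives that appear are at most $\operatorname{Im}s(i)$ in modulus. We get $\mathbb E|s(i)|^{2n}\le C_n\mathbb E(1+|s(i)|)^{2n-1}$, which bounds the moments. ∎

### 3.3. Proofs of Theorems 1.2 and 1.3

Fix $A$ and bounded deterministic numbers $b_e$. Combine Theorem 3.2 for $p=2$ with (3.2) and (3.5). With probability at least $1-N^{-D}$, every unit vector $\psi$ in the span of $\{\psi_k:|\lambda_k|\le A/N\}$ satisfies
$$\sum_eb_e\|\Pi_e\psi\|^2=2\langle b\rangle+O(N^{-c}).\tag{3.11}$$

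*Proof of Theorem 1.2.* Let $U_x$ be the matrix $U$ with angles $\theta_e+x|e|/|\Gamma|$. Let $X(\theta)$ be the zero set of $x\mapsto\det(1-U_x)$, with multiplicity. The zeros are real, since for nonreal $x$ either $U_x$ or its inverse is a strict contraction. By Hurwitz's theorem, $X(\theta)$ is vaguely continuous in $\theta$.

Take analytic branches $\lambda(x)$ of the eigenphases, lifted to $\mathbb R$, with unit eigenvectors $\psi(x)$. Then
$$\frac N2\lambda'(x)=\frac N{2|\Gamma|}\sum_e|e|\,\|\Pi_e\psi(x)\|^2\in[\mathfrak l^{-1},\mathfrak l].\tag{3.12}$$
In particular, the order of a zero equals $\dim\ker(1-U_x)$. For $\theta_e=k|e|$ and large $k$, the configuration $X(\theta)$ therefore agrees on any bounded interval with the points $|\Gamma|(k_n-k)$. By the Kronecker–Weyl theorem, $\Xi_\Gamma$ exists and has the law of $X(\theta)$ for uniform $\theta$.

For each fixed $x$, the phases of $U_x$ are uniform. By (3.11), outside an event of probability $N^{-D}$, the speed (3.12) is $1+O(N^{-c})$ for all branches with $|\lambda(x)|\le A/N$. By Fubini's theorem and the bounds in (3.12), with probability $1-o(1)$ we have
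$$\tfrac N2\lambda(x)=\tfrac N2\lambda(0)+x+o(1)$$
for bounded $x$ and all branches with $N\lambda(0)$ bounded. So $X(\theta)$ is locally within $o(1)$ of the reflected eigenphase process. Theorem 3.3 and Proposition 3.4 show that this process converges to $\mathrm{Sine}_1$, which is invariant under reflection.

By (3.12), the number of points of $X(\theta)$ in $[-A,A]$ is at most $C_A\operatorname{Im}s(i)$. It has bounded moments, so the correlation measures converge.

For the gaps, choose $\phi\in C_c(\mathbb R)$ with $\int\phi=\pi$. On configurations with ordered points $y_i$, consider
$$\sum_i\phi(y_i)F(y_{i+1}-y_i,\dots,y_{i+m}-y_{i+m-1}).$$
This functional is vaguely continuous and is dominated by a local point count. By Weyl's law, its mean under $\Xi_\Gamma$ is the inner limit in the theorem. That mean converges to the mean under $\mathrm{Sine}_1$. ∎

*Proof of Theorem 1.3.* Let $f$ be an eigenfunction with amplitude vector $\psi$ and wave number $k$. Then $\int_e|f|^2=(|e|+O(1/k))\|\Pi_e\psi\|^2$ and $\|f\|_\infty\le2\|\psi\|_\infty$. It therefore suffices to show that the normalized amplitude vector satisfies $\|\psi\|_\infty<N^{-1/2+\mathfrak a/2}$, and satisfies (3.11), with error less than $N^{-c}$, for the weights $|e|$ and $b_e|e|$.

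Let $\mathfrak B$ be the closed set of angles for which some unit vector with $\|(U-1)\psi\|\le N^{-5}$ fails one of these conditions. Such a vector is within $O(N^{-4})$ of the span of the $\psi_k$ with $|\lambda_k|\le1/N$. By (3.2) and (3.11), $\mathbb P(\mathfrak B)\le N^{-D-10}$ for a suitable $c$.

If $f_n$ is exceptional, then $(k|e|)_e\in\mathfrak B$ for all $|k-k_n|\le N^{-6}$. Since $\mathfrak B$ is closed, the set of $k$ with $(k|e|)_e\in\mathfrak B$ has upper density at most $\mathbb P(\mathfrak B)$. By (3.12), a unit interval contains $O(N)$ of the $k_n$. The claim follows. ∎

## 4. Local Resampling of Phases

### 4.1. Setting and notation

Adopt the parameters of Section 2.3. Fix an event $\Omega\subset\overline\Omega$ and a positive random variable $\mathcal N$. All estimates in this section are asserted with high probability on $\Omega$, simultaneously for all half-edges that appear.

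Write $t^+=t$ and $t^-=\bar t$. We say that $h$ is *$j$-shielded* from a set $F$ of edges if $\mathcal B_{\ell_j}(h)\cap F=\emptyset$.

**Definition 4.1.** A *wave field* of order $n$, with types $\sigma\in\{+,-\}^n$, is a random function $Z:\mathsf H^n\to\mathbb C$ that satisfies $|Z|\lesssim\mathcal N$ and the following two conditions on $\Omega$.

**(W1)** In each slot $i$,
$$Z(\dots,h,\dots)=\sum_{h\to f}t^{\sigma_i}(h,f)Z(\dots,f,\dots)+O(\xi_0\mathcal N).$$

**(W2)** Let $1\le j<j_*$, and let $\omega,\omega'\in\Omega$ agree outside $F$, where $|F|\le M_{j+1}^6$. If all entries of $\mathbf h$ are $j$-shielded from $F$, then
$$|Z'(\mathbf h)-Z(\mathbf h)|\lesssim\xi_j(\mathcal N+\mathcal N').$$

If $Z$ is a wave field, then so is $Z\otimes\bar Z$, with control parameter $\mathcal N^2$. For two slots $i,i'$ of opposite types, put
$$\operatorname{Tr}_{ii'}Z=\sum_f\mu(f)Z(\dots,f,\dots,f,\dots).$$
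A pairing $\mathfrak m$ of the slots $1,\dots,m$ is *admissible* for $(h_1,\dots,h_m)$ if paired slots have opposite types and equal half-edges. We write $\operatorname{Tr}_{\mathfrak m}$ for the product of the corresponding traces. The letter $\mathbf g$ denotes the remaining arguments of $Z$.

The main result of this section is the following.

**Proposition 4.2.** *Let $Z$ be a wave field of order $n\le n_0/2$.*

*(a) Suppose $1-|z|\le\xi_*$. Let $b_e$ be local weights with $|b_e|\lesssim1$ on $\Omega$, and let $\mathbf h_e\in e^m$ be deterministic. Then*
$$\frac1N\sum_eb_eZ(\mathbf h_e;\mathbf g)=\frac1N\sum_eb_e\sum_{\mathfrak m\text{ admissible for }\mathbf h_e}\operatorname{Tr}_{\mathfrak m}Z(\mathbf g)+O(\xi_4\mathcal N).$$

*(b) Suppose that all types are equal, or that $1-|z|\le\xi_*$ and all traces $\operatorname{Tr}_{ii'}Z$ are $O(\xi_4\mathcal N)$. Then*
$$\max_{\mathbf h}|Z(\mathbf h)|^2\lesssim M_9N^{-n}\sum_{\mathbf h}|Z(\mathbf h)|^2+\xi_{j_*}\mathcal N^2.$$

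We use (W2) in the following way. Condition on everything except the phases, or only the signs, on $F$. If the resulting fibre meets $\Omega$, choose a point $\omega^\circ$ of the intersection at which $\mathcal N$ is at most twice its infimum there. At every point $\omega$ of the intersection, the shielded values of $Z$ then equal their values at $\omega^\circ$ up to $O(\xi_j\mathcal N(\omega))$. We call this replacement *freezing* $Z$. It requires no information outside $\Omega$.

### 4.2. Averaging over signs

**Lemma 4.3.** *Let $1\le j<j_*$. Consider a sum $\sum_ac_aZ(\mathbf f_a;\mathbf g)$ in which each term has a marked edge $e_a$. Assume:*

1. *the entries of $\mathbf f_a$ lie within distance $\ell_j/2$ of $e_a$ and are $j$-shielded from it;*
2. *$c_a$ is odd in $\chi_{e_a}$ and depends on no sign at distance more than $\ell_j$ from $e_a$;*
3. *on $\Omega$ we have $|c_a|\le\nu_a$, where $\nu$ depends only on $\omega^2$ and has total mass $O(1)$;*
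4. *on $\Omega$, the terms whose marked edges lie in any one ball of radius $3\ell_j$ have $\nu$-mass $O(\xi_j)$.*

*Then the sum is $O(\xi_{j+1}\mathcal N)$.*

*Proof.* Condition on $\omega^2$. Draw $M=M_{j+1}$ independent indices $a_i$ from the normalization of $\nu$. The sum equals the total mass of $\nu$ times the mean, over samples, of
$$\frac1M\sum_{i\le M}\frac{c_{a_i}}{\nu_{a_i}}Z(\mathbf f_{a_i};\mathbf g).\tag{4.1}$$
Consider the samples in which a marked edge lies within $3\ell_j$ of another marked edge or of $\mathbf g$. By assumption 4, they contribute $O(M^2\xi_j\mathcal N)$.

For any other sample, let $F$ be its set of marked edges. All arguments in (4.1) are $j$-shielded from $F$. Condition on the signs outside $F$ and freeze $Z$. Up to $O(\xi_j\mathcal N)$, (4.1) becomes an average of $M$ independent signs with fixed coefficients $O(\mathcal N(\omega^\circ))$. By Hoeffding's inequality it is $O(M^{-1/2}\mathcal N)$, except with probability smaller than any power of $N$.

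By Fubini's theorem and Markov's inequality, with high probability this bound fails for at most a fraction $1/N$ of the samples. The claim follows from (2.4). ∎

**Lemma 4.4.** *Let slots $1,2$ have opposite types. For $1\le j<j_*$ and $k=5\ell_j$, put $I(h)=\sum_f\pi^k(h,f)Z(f,f;\mathbf g)$. Then*
$$|I(h)|\lesssim\frac1N\sum_f|Z(f,f;\mathbf g)|+\xi_{j+1}\mathcal N.$$
*If $1-|z|\le\xi_*$, then $I(h)=\operatorname{Tr}_{12}Z(\mathbf g)+O(\xi_{j+1}\mathcal N)$.*

*Proof.* Apply (W1) once in each of the two slots. This gives
$$I(h)-(\pi I)(h)=\sum_{h'}\pi^k(h,h')\sum_{\substack{h'\to f,\ h'\to f'\\f\ne f'}}t^{\sigma_1}(h',f)\,t^{\sigma_2}(h',f')\,Z(f,f';\mathbf g)+O(\xi_0\mathcal N).$$
Each coefficient is $\chi_f\chi_{f'}$ times a function of $\omega^2$. Mark the edge of $f$.

By the girth assumption, all $h'\in\mathcal S_k(h)$ that have a child in a given ball of radius $3\ell_j$ descend from one element of $\mathcal S_{\ell_j}(h)$. Their total mass is $O(\xi_j)$ by Lemma 2.2(a). Lemma 4.3 therefore gives $\|I-\pi I\|_\infty\lesssim\xi_{j+1}\mathcal N$. Consequently
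$$I=\Big(\frac{1+\pi}2\Big)^TI+O(\xi_{j+1}\mathcal N),$$
and Lemma 2.3 gives both claims. ∎

### 4.3. Expansion along branches

Let $2\le j<j_*$ and $k=5\ell_j$. Iterating (W1) in the first $m$ slots gives
$$Z(\mathbf h;\mathbf g)=\sum_{f_i\in\mathcal S_k(h_i)}\ \prod_{i\le m}t^{\sigma_i}(h_i,f_i)\;Z(\mathbf f;\mathbf g)+O(M_j^C\xi_0\mathcal N).\tag{4.2}$$
Let $F$ be the set of edges in the $k$-th generations of the $h_i$. Then $|F|\le M_j^6$.

We call $(\mathbf h;\mathbf g)$ *separated* if distinct $h_i$ have disjoint sets $\mathcal B_k(h_i)$, and all the $f_i$ and all entries of $\mathbf g$ are $(j-1)$-shielded from $F$. In this case the coefficient in (4.2) depends on the signs in $F$ only through $\prod_i\chi_{f_i}$. The *even part* of (4.2) consists of the terms in which every half-edge occurs an even number of times among the $f_i$.

**Lemma 4.5.** *If $(\mathbf h;\mathbf g)$ is separated, the even part of (4.2) equals*
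$$\sum_{\mathfrak m\text{ admissible}}\ \sum_{\mathbf f}\ \prod_{\{i,i'\}\in\mathfrak m}\mathbf 1_{f_i=f_{i'}}\pi^k(h_i,f_i)\;Z(\mathbf f;\mathbf g)+O(\xi_j\mathcal N).$$

*Proof.* The indicator of an even term is $\mathbb E\prod_i\chi_{f_i}$. Apply the moment–cumulant formula to it. The even part becomes a sum over partitions of the $m$ slots into blocks of even size, with one free index $f$ for each block. The coefficients are bounded, and they equal one for pairings. Slots in one block have the same $h_i$.

By Lemma 2.2(a), the weights of any block have $\ell^1$ norm $O(1)$. For a block of size at least four this norm is $O(\xi_j)$.

It remains to treat a pair of equal types, say $(+,+)$. Fix the other indices and consider $\sum_ft(h,f)^2Z(f,f;\dots)$. Condition on the phases outside the $k$-th generation of $h$ and freeze $Z$. By (2.9), up to $O(\xi_{j-1}\mathcal N)$ the sum equals
$$\gamma_h\sum_f\tau^{\mathcal B_L(h)}(h,f)^2a_f,\qquad a_f=\gamma_f^{-1}Z(\omega^\circ;f,f;\dots).$$
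The $a_f$ do not depend on the phases in that generation. The third bound in (2.3) shows that the sum is $O(\xi_j\mathcal N)$. ∎

*Proof of Proposition 4.2(a).* The edges within distance $2\ell_2$ of $\mathbf g$ contribute $O(M_2^C\mathcal N/N)$ to either side. For the other edges, use (4.2) with $j=3$. The tuples $(\mathbf h_e;\mathbf g)$ are separated.

In a term that is not even, mark the edge of a half-edge that occurs an odd number of times. There are at most $M_3^{5m}$ terms for each $e$, with coefficients $O(1/N)$. After division by $M_3^{5m}$, Lemma 4.3 applies with $j=1$. These terms thus sum to $O(M_3^{5m}\xi_2\mathcal N)$.

Lemma 4.5, followed by Lemma 4.4 for each pair, evaluates the even part with error $O(\xi_4\mathcal N)$. ∎

*Proof of Proposition 4.2(b).* Fix $\mathbf h$. The intervals $(\ell_{j+2},3\ell_{j-1}]$ with $j=10,14,\dots,10+4n^2$ are disjoint. Choose one that contains none of the pairwise distances between the $h_i$. The $h_i$ then form clusters of diameter at most $\ell_{j+2}$, at mutual distances greater than $3\ell_{j-1}$.

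Around one vertex of each cluster take the ball of radius $\ell_{j+2}+2$. A non-backtracking path that starts in this tree reaches its boundary in at most $2\ell_{j+2}+4$ steps. Iterate (W1) in every slot until this happens. This produces $M_{j+2}^C$ terms with coefficients $O(1)$. In each term the branches of the arguments point away from their clusters, so the tuple is separated. At the cost of a factor $M_{j+2}^C$, we may therefore assume that $\mathbf h$ is separated.

Expand all slots by (4.2). Condition on everything except the signs on $F$, and freeze $Z$. Up to $O(M_j^C\xi_{j-1}\mathcal N)$, the value $Z(\mathbf h)$ is a fixed polynomial of degree at most $n$ in independent signs. By hypercontractivity [Bo], with high probability this polynomial is at most $N^\varepsilon$ times its $L^2$ norm.

The squared $L^2$ norm is the even part of the expansion of the frozen field $Z\otimes\bar Z$ at $(\mathbf h,\mathbf h)$. Undo the freezing, at a cost $O(M_j^C\xi_{j-1}\mathcal N^2)$, and apply Lemma 4.5.

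An admissible pairing that joins two slots of the same factor exists only under the second hypothesis. By Lemma 4.4 and the trace bound, it contributes $O(\xi_{j+1}\mathcal N^2)$. Every other admissible pairing matches the slots of $Z$ with those of $\bar Z$. By Cauchy–Schwarz, and then Lemma 4.4 in each slot, it contributes at most
$$\sum_{\mathbf f}\prod_i\pi^k(h_i,f_i)\,|Z(\mathbf f)|^2\lesssim N^{-n}\sum_{\mathbf f}|Z(\mathbf f)|^2+\xi_{j+1}\mathcal N^2.$$
Finally, $M_{j+2}^C\le M_9$ and $M_{j+2}^C\xi_{j+1}\le\xi_{j_*}$ by (2.4). ∎

## 5. Proof of the Local Law

*Proof of Theorem 3.1.* Take $n_0=4$ and $\xi_0=\max(N^{-\mathfrak a/4},\xi_*^{1/4})$, and fix $z$. Set
$$E=K-\mathcal K,\qquad\Lambda=\max_{x,y}|E_{xy}|,\qquad\Omega=\overline\Omega\cap\{\Lambda\le\xi_0\},\qquad\mathcal N=\Lambda+\xi_*^{1/2}.$$
We claim that $Z(h,g)=\alpha_h^\top E\alpha_g$ is a wave field with types $(+,+)$.

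By (2.10), $(S-zJ)E=O(\xi_*)$ and $E^\top=E+O(\xi_*)$. Together with (2.8), this gives (W1).

For (W2), subtract (2.11) from the resolvent identity $K'-K=K'\Delta K$. We obtain
$$E'(1-\Delta\mathcal K)=(1+\mathcal K'\Delta)E+O\big(|F|(\Lambda\Lambda'+\xi_*)\big).\tag{5.1}$$
Let $h,g$ be $j$-shielded from $F$. We use (2.12), the same estimate with $\omega$ and $\omega'$ exchanged, and (2.10). They give
$$(1-\Delta\mathcal K)\alpha_g=\alpha_g',\qquad(1+\mathcal K'\Delta)^\top\alpha_h'=\alpha_h,$$
up to errors $O(|F|\xi_j^2)$ in $\ell^1$. Multiplying (5.1) by $\alpha_h'^\top$ on the left and $\alpha_g$ on the right, we get
$$|Z'(h,g)-Z(h,g)|\lesssim|F|\big(\xi_j^2(\Lambda+\Lambda')+\Lambda\Lambda'+\xi_*\big)\lesssim\xi_j(\mathcal N+\mathcal N').$$
This proves the claim.

On $\Omega$ the entries of $K$ are $O(1)$. The Ward identity gives
$$\sum_{x,y}|K_{xy}|^2=\frac{2\operatorname{Re}\operatorname{tr}G-N}{1-|z|^2}\lesssim\frac N\eta.$$
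Also $\sum_{x,y}|\mathcal K_{xy}|^2\lesssim N$ and $\Lambda\lesssim\max|Z|$, by Lemma 2.2. Proposition 4.2(b) now gives
$$\Lambda^2\lesssim\frac{M_9}{N\eta}+\xi_{j_*}(\Lambda^2+\xi_*).$$
Hence, with high probability,
$$\Lambda\le\xi_0\quad\Longrightarrow\quad\Lambda\le\tfrac12\big(\xi_0^{-1/2}(N\eta)^{-1/2}+\xi_*^{1/3}\big)\le\xi_0/2.\tag{5.2}$$

Impose (5.2) and $\overline\Omega(z)$ on a net of mesh $N^{-20}$. We have $\|\partial_zK\|\le N^2$, and $|\partial_zr_h|\le N$ by Cauchy's estimate. So $K$ and $\mathcal K$ change by $O(N^{-10})$ between a point of the net and nearby points.

At $|z|=1/6$, a Neumann series gives $\|K\|_{\ell^\infty\to\ell^\infty}\le6$. There $E=K(1-(S-zJ)\mathcal K)=O(\xi_*)$. Starting from this circle, (5.2) propagates through the net. This proves (3.1) with $c=c_*/3$. ∎

## 6. Gaussian Moments of Eigenvectors

In this section we prove Theorem 3.2.

### 6.1. Setting and notation

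Fix $p$ and $D$, and let $n_0=2p$. Choose $W=N^{\mathfrak w}$ with $W^{10p^2}\le\min(N^c,\xi_*^{-1})$, where $c$ is from Theorem 3.1. Put $\eta=W/N$, $z=1-\eta$ and $\xi_0=W^{-1/2}$. The spectral window is the positive matrix
$$P=\eta(G+G^*-1)=\eta(1-z^2)GG^*.$$
It commutes with $\mathcal C$, and its eigenvalues satisfy $P_k\asymp\eta^2/(\eta^2+\lambda_k^2)$. Since $G^*=\mathcal CG\mathcal C$,
$$P\delta_x=\eta(KS\delta_x+\mathcal CK\delta_x-\delta_x)=\eta(z\omega_xK\delta_{\bar x}+\mathcal CK\delta_x).\tag{6.1}$$

We first show that, with high probability,
$$(P^2S)|_e=\eta\big(\Theta_e+O(\xi_0)\big),\qquad\operatorname{tr}P^2=W(1+O(\xi_0)).\tag{6.2}$$
We have $G^2=\partial_z(zG)$. Cauchy's estimate on a circle of radius $\eta/2$, together with (3.4), gives $\eta G^2|_e=O(\xi_0)$. Expanding the square of $P$ then gives $P^2|_e=\eta(\rho_e+O(\xi_0))$. With (3.5), this proves the second estimate. For the first, write $S=U\bar J$. Since $P_k^2|e^{i\lambda_k}-1|\le C\eta P_k$ and $P_{xx}\lesssim\eta$, the entries of $P^2(U-1)$ are $O(\eta^2)$.

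Let $\Omega\subset\overline\Omega$ be the event of high probability on which (6.2) holds and
$$|(K-\mathcal K)_{xy}|\lesssim W^{-1/2},\qquad\|\psi_k\|_\infty^2\lesssim N^{-1},\qquad|b_e|+\|\Theta_e\|\lesssim1.$$
Let $\mathcal U$ be the set of the vectors
$$V_h^+=\sqrt\eta\,K\alpha_h,\qquad V_h^-=\mathcal CV_h^+.$$
By Lemma 2.2(b), on $\Omega$ they satisfy
$$\|V_h^\pm\|_\infty\lesssim\sqrt\eta,\qquad\|V^\pm_h\|_q\lesssim N^{1/q-1/2}\quad(2\le q\le p).\tag{6.3}$$
Let $[\![a]\!]$ be the least $\ell^1$ norm of coefficients that express a vector $a$ as a combination of $\mathcal U$. By Lemma 2.2(a), (6.1) and $\|a\|_1\le\sqrt N\|a\|_2$,
$$[\![K\delta_x]\!]\lesssim\eta^{-1/2},\qquad[\![P\delta_x]\!]\lesssim\eta^{1/2},\qquad[\![Pa]\!]\lesssim W^{1/2}\|a\|_2.\tag{6.4}$$

### 6.2. Traceless forms

Let $Q(a,b)=a^\top Sb$, so that $Q(\psi_k,\psi_l)=\mathbf 1_{k=l}$. For multilinear forms $X,Y$ on $\mathbb C^{\mathsf H}$, define
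$$(X,Y)=\sum_{k_1,\dots,k_p}P_{k_1}\cdots P_{k_p}\,\overline{X(\psi_{k_1},\dots,\psi_{k_p})}\,Y(\psi_{k_1},\dots,\psi_{k_p}),$$
$$\operatorname{tr}_{ij}Y=\sum_kP_k^2\,Y(\dots,\psi_k,\dots,\psi_k,\dots)=\sum_xY(\dots,P\delta_x,\dots,\mathcal CP\delta_x,\dots).$$
The last equality holds because $\sum_k\psi_k\psi_k^\top=S$.

Let $Q_{ij}$ denote $Q$ in slots $i,j$. For a partial matching $\mathfrak m$ of the slots, let $Q_{\mathfrak m}=\prod_{\{i,j\}\in\mathfrak m}Q_{ij}$. Let $\mathcal I$ be the span of the forms $Q_{ij}A$, where $A$ is a form in the other slots. The space $\mathcal I$ does not depend on $\omega$.

Since $(Q_{ij}A,Y)=(A,\operatorname{tr}_{ij}Y)$, the orthogonal complement of $\mathcal I$ consists of the traceless forms. Write $Y^0$ for the projection of $Y$ onto it. This is the classical decomposition of tensors under the orthogonal group, with weights $P_k$.

For a set $\mathcal V$ of vectors, let $\|Y\|_{\mathcal V}$ be the supremum of $|Y|$ over arguments in $\mathcal V$.

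**Lemma 6.1.** *Let $\mathcal V\supset\mathcal U$ consist of vectors of $\ell^2$ norm $O(1)$. On $\Omega$, every $X\in\mathcal I$ satisfies*
$$\|X\|_{\mathcal V}\lesssim W^{-1}\max_{i,j}\|\operatorname{tr}_{ij}X\|_{\mathcal V}.$$
*Consequently $\|Y^0\|_{\mathcal V}\lesssim\|Y\|_{\mathcal V}$ for every $Y$.*

*Proof.* By (6.4), taking one trace increases the norm by a factor $O(W)$. The second claim thus follows from the first, applied to $Y-Y^0$.

By induction on the order, we can write $X=\sum_{\mathfrak m\ne\emptyset}Q_{\mathfrak m}A_{\mathfrak m}$ with all $A_{\mathfrak m}$ traceless. Let $A_*=\max_{\mathfrak m}\|A_{\mathfrak m}\|_{\mathcal V}$.

Suppose $\{i,j\}\notin\mathfrak m$. If $\mathfrak m$ covers neither slot, then $\operatorname{tr}_{ij}(Q_{\mathfrak m}A_{\mathfrak m})=0$. Otherwise the trace removes one factor $Q$ and applies $P^2$ to one argument. By (6.4), its norm is then $O(W^{1/2}A_*)$. Hence for every nonempty matching $\mathfrak n$,
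$$(\operatorname{tr}P^2)^{-|\mathfrak n|}\operatorname{tr}_{\mathfrak n}X=\sum_{\mathfrak m\supset\mathfrak n}Q_{\mathfrak m\setminus\mathfrak n}A_{\mathfrak m}+O(W^{-1/2}A_*).$$
Downward induction on $|\mathfrak n|$ gives
$$A_*\lesssim W^{-1}\max_{i,j}\|\operatorname{tr}_{ij}X\|_{\mathcal V}+W^{-1/2}A_*.$$
Absorb the last term and use $\|X\|_{\mathcal V}\lesssim A_*$. ∎

### 6.3. The traceless part of a moment

Consider the form
$$Y(a_1,\dots,a_p)=N^{p/2-1}\sum_eb_e\prod_{i=1}^pa_i(x_{e,i}).\tag{6.5}$$
Put $\mathcal N=\|Y^0\|_{\mathcal U}+W^{-p}$ and $Z^\sigma(\mathbf h)=Y^0(V_{h_1}^{\sigma_1},\dots,V_{h_p}^{\sigma_p})$.

**Lemma 6.2.** *Each $Z^\sigma$ is a wave field on $\Omega$.*

*Proof.* By (2.8),
$$V_h^+-\sum_{h\to f}t(h,f)V_f^+=\sqrt\eta\,\beta_h+a,\qquad[\![a]\!]\lesssim\xi_*.$$
Let $\mathcal V=\mathcal U\cup\{N^{1/p-1/2}\delta_x\}_x$. Hölder's inequality and (6.3) give $\|Y\|_{\mathcal V}\lesssim1$. By Lemma 6.1, $\|Y^0\|_{\mathcal V}\lesssim1$. The error in (W1) is therefore
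$$O(W^{1/2}N^{-1/p}+\xi_*\mathcal N)=O(\xi_0\mathcal N).$$
For slots of type $-$, apply $\mathcal C$.

For (W2), let $\omega,\omega'\in\Omega$ agree outside $F$. Since $K'=K+K\Delta K'$, every vector in $\mathcal U'$ has $[\![\cdot]\!]\lesssim|F|$. The same holds with $\omega,\omega'$ exchanged. So the norms $\|\cdot\|_{\mathcal U}$ and $\|\cdot\|_{\mathcal U'}$ differ by a factor $O(|F|^p)$.

We first compare the forms. The weights differ on at most $|F|d^{L+3}$ edges. By (6.3),
$$\|Y'-Y\|_{\mathcal U}\lesssim|F|\,d^LW^{p/2}/N\le N^{-1/2}.$$
Let $Y'^0$ be the traceless part of $Y'$ with respect to $P'$. The form $X=Y'^0-Y^0-(Y'-Y)$ lies in $\mathcal I$, and
$$\operatorname{tr}_{ij}X=(\operatorname{tr}_{ij}-\operatorname{tr}'_{ij})Y'^0-\operatorname{tr}_{ij}(Y'-Y).$$
By (6.1),
$$(P'-P)\delta_x=\eta(K\Delta K'S\delta_x+\mathcal CK\Delta K'\delta_x).$$
The rows of $\sqrt\eta\,K'$ have $\ell^2$ norm $O(1)$. Hence $\sum_x[\![(P'-P)\delta_x]\!]\lesssim|F|\sqrt N$. Combining this with (6.4) in the other traced slot, we get
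$$\|(\operatorname{tr}_{ij}-\operatorname{tr}'_{ij})Y'^0\|_{\mathcal U}\lesssim|F|^CW^{1/2}\mathcal N'.$$
Lemma 6.1 now yields
$$\|Y'^0-Y^0\|_{\mathcal U}\lesssim|F|^CW^{-1/2}\mathcal N'+N^{-1/2}\lesssim\xi_j\mathcal N'.\tag{6.6}$$

We next compare the vectors. We have
$$V_h'^+-V_h^+=\sqrt\eta\,K'(\alpha_h'-\alpha_h+\Delta K\alpha_h).$$
If $h$ is $j$-shielded, the vector in parentheses has $\ell^1$ norm $O(|F|\xi_j^2)$, by (2.12) and the bound on $K-\mathcal K$. So $V_h'^\pm-V_h^\pm$ is a combination of $\mathcal U'$ with coefficients of total size $O(|F|\xi_j^2)$. Together with (6.6), this proves (W2). ∎

**Proposition 6.3.** *With high probability, $\|Y^0\|_{\mathcal U}\lesssim\xi_5W^{-p/2}$.*

*Proof.* We first bound the traces $\operatorname{Tr}_{ij}Z^\sigma$. Fix the arguments in the other slots, and omit them from the notation. Insert (6.1) into $\operatorname{tr}_{ij}Y^0=0$. The terms in which both slots have the same type are $O(W\xi_4\mathcal N)$ by Proposition 4.2(a).

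The tensor
$$\sum_xK\delta_x\otimes\mathcal CK\delta_x=\sum_k|1-ze^{i\lambda_k}|^{-2}\,\psi_k\otimes\psi_k$$
is symmetric. The two terms with opposite types are therefore positive multiples of the same sum, and we get
$$\frac\eta N\sum_xY^0(K\delta_x,\mathcal CK\delta_x)=\frac\eta N\sum_xY^0(\mathcal CK\delta_x,K\delta_x)=O(\xi_4\mathcal N).$$
Write $\delta_x=\sum_{h\in\{x,\bar x\}}a_{xh}\alpha_h$, and apply Proposition 4.2(a) to these two sums. Up to $O(\xi_4\mathcal N)$, each equals the corresponding trace multiplied by $N^{-1}\sum_{x,h}|a_{xh}|^2\gtrsim1$. Thus
$$\operatorname{Tr}_{ij}Z^\sigma=O(\xi_4\mathcal N)\qquad\text{whenever }\sigma_i\ne\sigma_j.\tag{6.7}$$

Next we bound the Hilbert norm of $Y^0$. By orthogonality and (6.5),
$$(Y^0,Y^0)=(Y,Y^0)=N^{p/2-1}\sum_e\bar b_e\,Y^0(P\delta_{x_{e,1}},\dots,P\delta_{x_{e,p}}).$$
By (6.1), this is $W^{p/2}$ times a bounded number of averages of the form in Proposition 4.2(a). In view of (6.7),
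$$(Y^0,Y^0)\lesssim W^{p/2}\xi_4\mathcal N.$$

Finally, $\sum_hV_h^\pm(V_h^\pm)^*\lesssim P/\eta$ as positive matrices. Hence
$$N^{-p}\sum_{\mathbf h}|Z^\sigma(\mathbf h)|^2\lesssim W^{-p}(Y^0,Y^0)\lesssim\xi_4W^{-p/2}\mathcal N.$$
Proposition 4.2(b) applies, by (6.7), and gives
$$\mathcal N^2\lesssim M_9\xi_4W^{-p/2}\mathcal N+\xi_{j_*}\mathcal N^2+W^{-2p}.$$
Since $M_9\xi_4+W^{-p/2}\le\xi_5$, the claim follows. ∎

### 6.4. Proof of Theorem 3.2

Let $\mathcal V=\mathcal U\cup\{\psi_k:|\lambda_k|\le\eta\}$. For these eigenvectors $P_k\asymp1$, so $[\![\psi_k]\!]\lesssim W^{1/2}$ by (6.4). Proposition 6.3 gives $\|Y^0\|_{\mathcal V}\lesssim\xi_5$.

Set
$$\widetilde Y=Y-\sum_{\mathfrak m}\Big\langle b_e\prod_{\{i,j\}\in\mathfrak m}\Theta_e(x_{e,i},x_{e,j})\Big\rangle Q_{\mathfrak m},$$
where the sum is over pairings. We prove $\|\widetilde Y\|_{\mathcal V}\lesssim\xi_5$ by induction on the even order, keeping $W$ fixed. For order zero, $\widetilde Y=0$.

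Let $Y_{ij}$ be the form (6.5) in the slots other than $i,j$, with the local weights $b_e\Theta_e(x_{e,i},x_{e,j})$. All vectors in $\mathcal V$ satisfy the $\ell^q$ bounds in (6.3). So (6.2) and Hölder's inequality give, in the norm $\|\cdot\|_{\mathcal V}$,
$$W^{-1}\operatorname{tr}_{ij}Y=Y_{ij}+O(\xi_0),\qquad W^{-1}\operatorname{tr}_{ij}Q_{\mathfrak m}=\mathbf 1_{\{i,j\}\in\mathfrak m}\,Q_{\mathfrak m\setminus\{\{i,j\}\}}+O(\xi_0).$$
Therefore $W^{-1}\operatorname{tr}_{ij}\widetilde Y=\widetilde Y_{ij}+O(\xi_0)$, which is $O(\xi_5)$ by the induction hypothesis.

The form $\widetilde Y-Y^0$ lies in $\mathcal I$ and has the same traces as $\widetilde Y$. Lemma 6.1 gives $\|\widetilde Y-Y^0\|_{\mathcal V}\lesssim\xi_5$, which completes the induction. Evaluating $\widetilde Y$ on eigenvectors gives (3.6). ∎

## Appendix A. Proofs of Results from Section 2

### A.1. Proof of Proposition 2.1

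We omit the superscript $\mathcal T$. We use the identity $\operatorname{Re}y(q)=(1-|q|^2)/|1+q|^2$. It implies that $\mathbb E\operatorname{Re}y(q)=1$ if the law of $q$ is rotation invariant in the open disc.

**Part (a).** Let $h$ have $n\ge2$ children. The corresponding variables $q_1,\dots,q_n$ are independent and rotation invariant. Put
$$y_i=y(q_i),\qquad g_i=(1-|q_i|^2)^{-1},\qquad m_i=|1+y_i|^2\ge1,\qquad m=\sum_im_i.$$
Each $g_i$ is at most the value of $\gamma$ at the $i$-th child, and $g_i=1$ if that edge absorbs. We have $\operatorname{Re}y_i=m_i/(4g_i)$. The recursion (2.2) gives
$$\gamma_h=\frac{|1+\sum_iy_i|^2}{\sum_im_i/g_i}\le n\min(g_{\max},\,m\,g_{\min}).$$
Given the $g_i$, the variables $m_i=4/|1+q_i|^2$ are tight, uniformly in the $g_i$. So for all $p$ and $\delta>0$,
$$\mathbb E[\gamma_h^p\mid g]\le\delta g_{\max}^p+C_{p,\delta}\,g_{\min}^p.\tag{A.1}$$

To bound the first moment, average over the independent conjugations $q_i\mapsto\bar q_i$. They preserve $m_i$ and $g_i$. The average of $|1+\sum_iy_i|^2$ is
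$$m-(n-1)+2\sum_{i<j}\operatorname{Re}y_i\operatorname{Re}y_j.$$
By Cauchy–Schwarz, $(\sum_im_i/g_i)^{-1}\le m^{-2}\sum_im_ig_i$. Hence
$$\mathbb E[\gamma_h\mid g]\le\sum_ig_i\,\mathbb E\Big[\Big(1-\frac1m\Big)\frac{m_i}m\,\Big|\,g\Big]+\frac n4.$$
As $g_{\min}\to\infty$, the $q_i$ converge to independent uniform points of the circle. By symmetry, each coefficient of $g_i$ tends to $(1-\mathbb E[1/m])/n<1/n$. So there are $A$ and $\vartheta<1$ such that all coefficients are at most $\vartheta/n$ when $g_{\min}\ge A$.

When $g_{\min}<A$, use (A.1) with $p=1$. Altogether,
$$\mathbb E\gamma_h\le(\vartheta+d\delta)\max_i\mathbb Eg_i+C.$$
Choose $\delta$ with $\vartheta+d\delta<1$. Induction from the leaves bounds the first moment.

For higher moments, use $g_{\min}^p\le g_1^{p/2}g_2^{p/2}$ in (A.1). By independence,
$$\mathbb E\gamma_h^p\le d\delta\max_i\mathbb Eg_i^p+C\big(\max_i\mathbb Eg_i^{p/2}\big)^2.$$
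This bounds the moments of orders $2,4,8,\dots$ in turn.

**Part (b).** For $h\to f$, the definition of $\tau$ gives
$$|\tau(h,f)|^2\frac{\gamma_h}{\gamma_f}=\frac{\operatorname{Re}y(q_f)}{\sum_{h\to f'}\operatorname{Re}y(q_{f'})}\cdot\frac{|z\omega_f|^2(1-|r_f|^2)}{1-|q_f|^2}.\tag{A.2}$$
The second factor is at most one. For $f\in\mathcal S_k(h)$, let $\phi_f$ be the product of the first factors along the path. Then $\sum_f\phi_f=1$ and $|\tau(h,f)|^2\le\gamma_f\phi_f$.

Consider a half-edge $f_1$ on this path and a sibling $f_2$. The factor at $f_1$ is at most $x/(1+x)$, where $x=\operatorname{Re}y(q_{f_1})/\operatorname{Re}y(q_{f_2})$. Its $p$-th power is at most $x/p$. The phases of the descendants of $f_1$ determine all later factors. Given these phases, $\mathbb Ex\le C$ by independence and part (a). Integrating the factors one at a time, we obtain $\mathbb E\phi_f^p\le(C/p)^k$.

Let $\gamma_*$ and $\phi_*$ be the maxima of $\gamma_f$ and $\phi_f$ over $\mathcal S_k(h)$, and put $X=\gamma_*^2\phi_*^{1/2}$. By Cauchy–Schwarz,
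$$\mathbb EX^p\le C_p(Cd^2/p)^{k/2}\le N^{-D-2}\tag{A.3}$$
if $p$ is large in terms of $m$ and $D$. Since $|\tau(h,f)|\le X$, Markov's inequality gives the first bound in (2.3), with $c=1/p$.

For the other two bounds, condition on the phases outside generation $k$. We use the dimension-free inequality
$$\|\Phi-\mathbb E\Phi\|_p\le C_p\big\||\nabla\Phi|\big\|_p$$
for independent uniform angles. It follows from the Gaussian case [Pi], since the uniform law is a Lipschitz image of the Gaussian law.

Normalize $\max_f|a_f|=1$. Both $r_h$ and $\Phi=\sum_f\tau(h,f)^2a_f$ are holomorphic in the phases of generation $k$. Their conditional means are their values when these phases vanish, namely $r_h^{\mathcal T\cap\mathcal B_{k-1}(h)}$ and $0$. By (A.3), it suffices to show that both gradients are at most $CX$.

Write $\tau_f=\tau(h,f)$. Differentiating (2.2) gives
$$\partial r_h/\partial r_f=\tau_f^2,\qquad\partial_{\theta_f}r_h=2i\tau_f^2r_f.\tag{A.4}$$
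Thus $|\nabla r_h|\le2\gamma_*\phi_*^{1/2}$.

Next, replace each $r_f$ in generation $k$ by $r_f+\zeta a_f$. Then $\Phi=\partial_\zeta r_h$ at $\zeta=0$, so
$$\partial_{\theta_f}\Phi=2i\tau_f^2a_f+4ir_f\tau_f\,\partial_\zeta\tau_f.$$
For $|\zeta|\le1/(4\gamma_*)$, (A.2) gives $\sum_f|\tau_f(\zeta)|^2\le4\gamma_*$. Cauchy's estimate yields $\|\partial_\zeta\tau\|_2\le8\gamma_*^{3/2}$. Since $\max_f|\tau_f|\le(\gamma_*\phi_*)^{1/2}$, we get $|\nabla\Phi|\le CX$, uniformly in the $a_f$.

**Part (c).** The coefficient $r_h$ depends on $z$ only through the products $z\omega_e$. By (A.4), $|z\partial_zr_h|\le2\sum_f\gamma_f$, where the sum is over the descendants of $h$ in $\mathcal T$. There are at most $N^{1/4}$ of them. Integrate along the segment from $z$ to $1$ and use part (a). ∎

### A.2. Proof of Lemma 2.2

On $\overline\Omega$, the quantities $|1+r_h|$, $|1+q_h|$ and $1-|r_h|$ are all $\gtrsim1$. By (2.5),
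$$y(r_h)=\sum_{h\to f}y(q_f)+O(\xi_*).$$
If this relation were exact, the vertex conditions would give
$$S\beta_h=\sqrt{\gamma_h}\,\delta_h+\sum_{h\to f}q_f\,\beta_h(\bar f)\,\delta_{\bar f}.$$
Subtracting $zJ\beta_h$ gives (2.8).

Estimate (2.9) also follows from (2.5). By (A.2), $\sum_{h\to f}|t(h,f)|^2\le1+O(\xi_*)$. With (2.3) and (2.9), this gives the bounds on $t$. The vectors $\alpha_h,\alpha_{\bar h}$ are the columns of $1-zJ_eR_e$ multiplied by $\sqrt{\gamma_h},\sqrt{\gamma_{\bar h}}$, and this matrix has inverse $O(1)$. This proves (a).

The vectors $\beta_f$ in (2.7) have disjoint supports, so $\|u_h\|_2\lesssim1$. Moreover $u_h(h)=\sqrt{\gamma_h}\,r_h$ and $u_h(\bar h)=0$. This gives the formula for $\mathcal K|_e$.

Let $\mathcal T$ be a ball of radius $10L$, and let $K^{\mathcal T}$ be the matrix (2.1) with phases $\omega^{\mathcal T}$. With the coefficients $r^{\mathcal T}$, identity (2.8) is exact. So $K^{\mathcal T}$ is given by (2.7) with these coefficients and with all generations included. In particular its entries are $O(1)$. Compare the generations below $L$ by (2.5), and bound the others by (2.3). We obtain
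$$\mathcal K\delta_x=K^{\mathcal T}\delta_x+O(\xi_*)\qquad\text{for }x\text{ within distance }4L\text{ of the center}.\tag{A.5}$$
The matrix $K^{\mathcal T}$ is symmetric, inverts $S-zJ^{\mathcal T}$, and obeys the resolvent identity. The entries of $\mathcal K$ vanish beyond distance $L+2$. Center $\mathcal T$ at the column under consideration. Then (A.5) transfers these three properties to $\mathcal K$, which proves (2.10) and (2.11).

For (2.12), both $r_h$ and $r_h'$ are within $\xi_j^2$ of $r_h^{\mathcal B_{\ell_j}(h)}$, which is the same for $\omega$ and $\omega'$. Hence
$$\alpha_h'-\alpha_h=-z(\omega_h'-\omega_h)\sqrt{\gamma_h}\,r_h\,\delta_{\bar h}+O(\xi_j^2).$$
The main term cancels the contribution of $u_h(h)$ to $\Delta u_h$. On every other half-edge of $F$, $u_h$ is $O(\xi_j^2)$ by part (a). ∎

### A.3. Proof of Lemma 2.3

Put $y_f=y(q_f)$ and $Y_h=\sum_{h\to f}y_f$. All identities below hold up to factors $1+O(\xi_*)$. The entry $\pi(h,f)$ is given by the right side of (A.2). So the row sums are at most $1+O(\xi_*)$, and they equal $1+O(\xi_*)$ if $1-|z|\le\xi_*$.

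Before normalization,
$$\mu(h)=\frac{4\operatorname{Re}Y_h\operatorname{Re}y_{\bar h}}{|Y_h+y_{\bar h}|^2}.$$
The denominator depends only on $v(h)$. The parents of $f$ are the half-edges $h\ne\bar f$ at $v(\bar f)$, and the sum of $y_{\bar h}$ over them is $Y_{\bar f}$. Therefore
$$(\mu\pi)(f)=\mu(\bar f)\frac{|z|^2(1-|r_f|^2)}{1-|q_f|^2}=\frac{|z|^2(1-|r_{\bar f}|^2)(1-|r_f|^2)}{|1-r_fq_{\bar f}|^2}\le\mu(f).$$

Now normalize $\mu$, so that $N^{-1}\lesssim\mu(h)\lesssim N^{-1}$. Divide $\pi$ by a factor $1+O(\xi_*)$ to obtain a matrix $\pi_0$ with $\pi_0\mathbf 1\le\mathbf 1$ and $\mu\pi_0\le\mu$. The deficits $a=\mathbf 1-\pi_0\mathbf 1$ and $b=\mu-\mu\pi_0$ satisfy $\mu(a)=\sum_fb(f)$. Define
$$\tilde\pi(h,f)=\pi_0(h,f)+\frac{a(h)b(f)}{\mu(a)},$$
omitting the second term if $\mu(a)=0$. This matrix is stochastic and preserves $\mu$. Also $\tilde\pi(h,f)\gtrsim1$ whenever $h\to f$.

Since $\deg v\ge3$, the arcs $h\to f$ with $v(h)=v$ connect all half-edges of the edges incident to $v$. These connected sets have bounded size, and they overlap for adjacent vertices. The spectral gap of $\Gamma$ therefore gives
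$$\mathcal E(u):=\frac12\sum_{h,f}\mu(h)\tilde\pi(h,f)|u(h)-u(f)|^2\gtrsim\operatorname{Var}_\mu(u).$$
In $L^2(\mu)$ we have $\|\frac{1+\tilde\pi}2u\|^2\le\|u\|^2-\frac12\mathcal E(u)$. So for some $T\lesssim1$, every row of $(\frac{1+\tilde\pi}2)^T\tilde\pi^k$ is within $N^{-2}$ of $\mu$ in $\ell^1$.

Since $\pi\le(1+O(\xi_*))\tilde\pi$, the bound on the entries follows. If $1-|z|\le\xi_*$, the rows of $\pi$ and $\tilde\pi$ differ by $O(\xi_*)$ in $\ell^1$. This gives the last claim. ∎

## References

[AISW] N. Anantharaman, M. Ingremeau, M. Sabri, B. Winn, *Absolutely continuous spectrum for quantum trees*, arXiv:2003.12765.

[AL] N. Anantharaman, E. Le Masson, *Quantum ergodicity on large regular graphs*, Duke Math. J. 164 (2015).

[AS] N. Anantharaman, M. Sabri, *Quantum ergodicity on graphs: from spectral to spatial delocalization*, Ann. of Math. 189 (2019).

[ASW] M. Aizenman, R. Sims, S. Warzel, *Absolutely continuous spectra of quantum tree graphs with weak disorder*, arXiv:math-ph/0504039.

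[BG] F. Barra, P. Gaspard, *On the level spacing distribution in quantum graphs*, J. Stat. Phys. 101 (2000).

[BGS] O. Bohigas, M.-J. Giannoni, C. Schmit, *Characterization of chaotic quantum spectra and universality of level fluctuation laws*, Phys. Rev. Lett. 52 (1984).

[BH] P. Bourgade, J. Huang, *Loop equations characterize random matrix statistics*, arXiv:2607.07617.

[BHY] R. Bauerschmidt, J. Huang, H.-T. Yau, *Local Kesten–McKay law for random regular graphs*, Comm. Math. Phys. 369 (2019).

[BK] G. Berkolaiko, J. P. Keating, *Two-point spectral correlations for star graphs*, J. Phys. A 32 (1999).

[Bo] A. Bonami, *Étude des coefficients de Fourier des fonctions de $L^p(G)$*, Ann. Inst. Fourier 20 (1970).

[BS] Á. Backhausz, B. Szegedy, *On the almost eigenvectors of random regular graphs*, Ann. Probab. 47 (2019).

[BW] G. Berkolaiko, B. Winn, *Relationship between scattering matrix and spectrum of quantum graphs*, arXiv:0801.4104.

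[FHS] R. Froese, D. Hasler, W. Spitzer, *Absolutely continuous spectrum for the Anderson model on a tree: a geometric proof of Klein's theorem*, Comm. Math. Phys. 269 (2007).

[GA] S. Gnutzmann, A. Altland, *Universal spectral statistics in quantum graphs*, Phys. Rev. Lett. 93 (2004).

[HHW] Y. He, J. Huang, X. Wang, *Bulk universality of random regular graphs*, arXiv:2610.08127.

[HMY] J. Huang, T. McKenzie, H.-T. Yau, *Ramanujan property and edge universality of random regular graphs*, arXiv:2412.20263.

[HY] J. Huang, H.-T. Yau, *Spectrum of random $d$-regular graphs up to the edge*, Comm. Pure Appl. Math. 77 (2024).

[KS] T. Kottos, U. Smilansky, *Periodic orbit theory and spectral statistics for quantum graphs*, Ann. Phys. 274 (1999).

[LPS] A. Lubotzky, R. Phillips, P. Sarnak, *Ramanujan graphs*, Combinatorica 8 (1988).

[MO] A. Maltsev, M. Osman, *Mesoscopic linear statistics for two ensembles of quantum graphs*, arXiv:2607.02356.

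[O] OpenAI, *GOE bulk universality for fixed-degree random regular graphs*, preprint (2026), github.com/openai/math.

[Pi] G. Pisier, *Probabilistic methods in the geometry of Banach spaces*, Lecture Notes in Math. 1206 (1986).

[PW] Z. Pluhař, H. A. Weidenmüller, *Universal quantum graphs*, arXiv:1312.2349.

[T] G. Tanner, *Unitary-stochastic matrix ensembles and spectral statistics*, J. Phys. A 34 (2001).
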